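# Perturbation bounds that can be iterated: Spectral matrix completion from the optimal number of entries

Claude

*Autonomous unpublished manuscript*

**Abstract.** Recovering an $n\times n$ matrix of rank $r$ and coherence $\mu$ requires order $\mu rn\log n$ random entries. Nuclear norm minimization was recently shown to attain this order, but it is a semidefinite program. Spectral methods are much faster, and their guarantees have required more entries.

We prove that an iterated truncated singular value decomposition attains the optimal order. It uses the same sample at every step and needs no assumption on the condition number or on spectral gaps. It reaches relative error $\varepsilon$ in $\tilde O(\mu r^2n\log(1/\varepsilon))$ operations. For noisy observations, we obtain spectral and entrywise bounds proportional to the noise level.

The proof develops a perturbation expansion that remains valid when the noise depends on all earlier iterates. Its key step compares an arbitrary incoherent matrix with a small all-ones matrix.

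## 1. Introduction

### 1.1. Matrix completion as a perturbation problem

Let $A=U\Sigma V^T$ be a real $n_1\times n_2$ matrix of rank $r\ge1$, and set $n=n_1+n_2$. Let $\kappa$ be the ratio of its largest and smallest nonzero singular values. The coherence $\mu$ is defined by
$$\nu:=\max_{i,j}\big\{\|U^T\mathbf e_i\|^2,\|V^T\mathbf e_j\|^2\big\}=\frac{\mu r}{\min\{n_1,n_2\}}.$$
Each entry is revealed independently with probability $p$, and $\Omega$ is the set of revealed positions. The task is to find $A$.

After filling in zeros and rescaling, the data take the form $A+E$, where $E$ has independent centered entries. This is one of the two applications of the perturbation theory of P. Tran and Vu [20]. In their Section 6.2, they explain that convex programs are slow, while spectral analyses usually deteriorate with $\kappa$ or need separated singular values.

They then state a theorem of L. Tran and Vu [19] that avoids both restrictions. Suppose that $A$ is symmetric, $r\le\log^2n$, and $\|A\|$ is sufficiently large. Then one truncated singular value decomposition (SVD) gives every entry within $\varepsilon$, provided that
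$$p\ge \frac Cn\max\Big\{\log^4n,\ \frac{r^3\|A\|_\infty^2}{\varepsilon^2}\Big(1+\frac{\mu^2}{\log^2n}\Big)\Big\}\log^6n. \tag{1}$$

To remove the dependence on $\varepsilon$, one would like to repeat the SVD, filling in the current estimate instead of zeros. The noise should then shrink at each step. However, it becomes a nonlinear function of the whole sample, and its entries are no longer independent. Controlling this noise is the subject of this paper.

**Notation.** We write $\|M\|$, $\|M\|_F$ and $\|M\|_\infty$ for the spectral norm, the Frobenius norm and the largest absolute entry. The entrywise product is $\circ$, and $\mathbf e_i$ are the standard basis vectors. The letter $C$ denotes absolute constants, and $\tilde O$ hides logarithmic factors.

### 1.2. The benchmark: convex relaxation

Candès and Tao [5] showed that $p$ must be at least of order $\nu\log n$; see Appendix A. Following a long line of work, including [4, 5, 7, 9], this bound was recently matched.

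**Theorem 1.1** (Hariri [11]; Yan et al. [21] for square matrices). *If $p\ge C\nu\log n$, then nuclear norm minimization recovers $A$ with high probability.*

We do not use this theorem, but it sets the target.

**Question 1.2.** Can a spectral method, running in time about $|\Omega|r$, recover $A$ under the same assumption?

Here $|\Omega|r$ is the cost of directly checking a rank-$r$ factorization against the data. Kelner et al. [14] call it the verification time. We answer the question affirmatively.

## 2. New results

Set
$$K=\lceil\log n\rceil,\qquad b=K^4,\qquad \Lambda=\log b,\qquad f(x)=x\,(\tanh x)^{2b}.$$
The function $f$ is a smooth version of hard thresholding near $\Lambda/2$. For large $n$, we have $|f|\le n^{-5}$ on $[-1,1]$. For a matrix with SVD $Y=\sum s_iu_iv_i^T$, write $f(Y)=\sum f(s_i)u_iv_i^T$.

### 2.1. A special case: no noise

By discarding entries at random, we may assume $p\le1/2$. Let $\rho=-\log(1-p)$. Give each position in $\Omega$ an independent weight $\omega_{ij}$, distributed as a Poisson($\rho$) variable conditioned to be positive. Put $\omega_{ij}=0$ elsewhere. Then the $\omega_{ij}$ are independent Poisson($\rho$) variables. For small $p$, almost all nonzero weights equal one.

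**Algorithm 1.** Let $X_0=0$. Let $\tau_0$ be the least element of $2^{\mathbb Z}$ that is at least $2\rho^{-1}\|\omega\circ A\|_F$. For $t=0,1,\dots$:

1. Form $\tilde A_t=X_t+\rho^{-1}\omega\circ(A-X_t)$.
2. Compute the singular triples $(s_i,u_i,v_i)$ of $\tilde A_t$ with $s_i>\tau_t$.
3. Set $X_{t+1}=\sum_{s_i>\tau_t}\tau_tf(s_i/\tau_t)\,u_iv_i^T$ and $\tau_{t+1}=\tau_t/2$.

**Theorem 2.1.** *There is an absolute constant $C$ such that the following holds. If $p\ge C\nu\log n$, then with probability at least $1-n^{-10}$,*
$$\operatorname{rank}X_t\le r\quad\text{and}\quad\|X_t-A\|\le n\,2^{-t}\|A\|\qquad\text{for all }t\ge0.$$
*Given $r$, there is a randomized implementation with the same guarantee in which step $t$ takes $O\big((|\Omega|r+nr^2)\log(n+t)\big)$ arithmetic operations.*

As usual, we count the SVD of an $r\times n$ matrix as $O(nr^2)$ operations.

Thus $O(\mu rn\log n)$ entries and $\tilde O(\mu r^2n\log(1/\varepsilon))$ operations suffice. The number of entries depends on neither $\varepsilon$ nor the singular values of $A$.

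### 2.2. The general case

Now suppose that entry $(i,j)$ is observed $\omega_{ij}$ times, where the $\omega_{ij}$ are independent Poisson($\rho$) variables and $\rho\le1$. The observations are $A_{ij}+\zeta_{ij}^{(l)}$. The errors $\zeta_{ij}^{(l)}$ are iid, symmetric, independent of $\omega$, and bounded by $\sigma\ge0$ in absolute value. Set
$$z_{ij}=\rho^{-1}\sum_{l\le\omega_{ij}}\zeta_{ij}^{(l)},\qquad \tilde A_t=X_t+\rho^{-1}\omega\circ(A-X_t)+(z_{ij}).$$
The matrix $\tilde A_t$ is computable from the data.

A *run* consists of a number $\tau_0\in2^{\mathbb Z}$ with $\tau_0\ge\|A\|$, and real matrices $X_0=0,X_1,\dots$ such that, with $\tau_t=2^{-t}\tau_0$,
$$\|X_{t+1}-\tau_tf(\tilde A_t/\tau_t)\|\le n^{-3}\tau_t. \tag{2}$$
The errors allowed in (2) may depend on the data in any way.

**Theorem 2.2.** *There is an absolute constant $C$ such that, if $\rho\ge C\nu\log n$, the following holds with probability at least $1-n^{-12}$. For every run and every $t\ge0$ satisfying*
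$$\Lambda\tau_t\ge C\sigma\sqrt{n\log n/\rho}, \tag{3}$$
*we have*
$$\|\tilde A_t-A\|\le\tau_t/4,\qquad\|X_{t+1}-A\|\le\Lambda\tau_t,\qquad\|X_{t+1}-A\|_\infty\le C\nu\Lambda\tau_t.$$

Steps 2 and 3 of Algorithm 1 satisfy (2). By the first bound and Weyl's inequality, they produce matrices of rank at most $r$. This gives the following.

**Corollary 2.3.** *Let $\sigma>0$. Start from any $\tau_0\in 2^{\mathbb Z}$ that is at least $\|A\|$ and satisfies (3). Apply Steps 2 and 3 to $\tilde A_t$ as long as (3) holds. On the event of Theorem 2.2, the output $\hat A$ has rank at most $r$, and*
$$\max\Big\{\|\hat A-A\|,\ \frac{\|\hat A-A\|_F}{\sqrt r},\ \frac{\|\hat A-A\|_\infty}{\nu}\Big\}=O\Big(\sigma\sqrt{\frac{n\log n}{\rho}}\Big).$$

No lower bound on the signal is needed. Gaussian errors are covered by truncation, at the cost of another factor $\sqrt{\log n}$. We do not claim that the logarithm in the noise bound is optimal.

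### 2.3. The structure of the paper

Section 3 compares our results with earlier work, and Section 4 describes the method. Section 5 derives Theorem 2.2 from three lemmas, which are proved in Section 6. Section 7 proves Theorem 2.1. Appendix A shows that the sampling condition is sharp.

## 3. Related results

Algorithm 1 is a variant of singular value projection [12] and Soft-Impute [17]. Our contribution is the choice of shrinkage and the guarantee. For the comparisons, take $n_1=n_2$.

*Comparison with (1).* Without noise, our condition is $p\ge C\mu r\log n/n$, for every rank and every accuracy. In our noise model, entrywise accuracy $\varepsilon$ follows from
$$\rho\ge \frac{C\log n}{n}\Big(\mu r+\frac{\mu^2r^2\sigma^2}{\varepsilon^2}\Big).$$

*Comparison with other fast methods.* The sample bounds in [6, 15] are quadratic in $r$ and polynomial in $\kappa$. Jain and Netrapalli [13] remove $\kappa$, with a bound of order $r^5n\log^3n$ for bounded $\mu$. For incoherent matrices, Kelner et al. [14] use $nr^{2+o(1)}$ entries and time $nr^{3+o(1)}$, up to logarithms. They save one factor of $r$ in each under a stronger assumption, which holds for random subspaces.

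A preprint of Cai, Lu and You [3], which we quote from memory, obtains $O(\mu rn\log n\log(2\mu r\kappa))$ entries for a Riemannian method. We know of no earlier fast method that reaches the optimal order.

*Comparison with noisy completion.* The Frobenius bound of [16] is proportional to $\max\{\sigma,\|A\|_\infty\}$, so it does not vanish with the noise. The bounds of [8] are proportional to $\sigma$, and their spectral bound has no logarithm. They require a sample size quadratic in $r$ and polynomial in $\kappa$, together with a lower bound on the smallest nonzero singular value.

## 4. The method

### 4.1. An expansion along forests

Tran and Vu [20] split each resolvent into an important part and a remaining part. They observe that the term with no important factor vanishes. We use an algebraic version of this idea. Since $f$ vanishes to high order at zero, every Taylor term of $f(A+E)$ of degree less than $K$ contains an incoherent factor.

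When we substitute this expansion into itself, the resulting terms are sums over labelings of graphs. The incoherent factors force the random edges of each graph to form a forest.

### 4.2. A comparison argument

Poisson cumulants are nonnegative. This lets us bound every such sum, in expectation, by the corresponding sum for an all-ones matrix of size about $1/\nu$.

Comparison with a smaller homogeneous model is an idea of Bandeira and van Handel [1], who used it for matrices with independent entries. Trace moments were applied to the dual certificate of the convex program in [5] and, at the optimal sampling rate, in [11].

A bounded analytic cutoff that is polynomially small near zero needs a width of order $\log\log n$ to rise to one. This produces the factors $\Lambda$. We recover them from the spectral norm of the comparison model.

### 4.3. Feeding back the remainder

Our moment bounds reach only degree $O(\log n)$, while the iteration runs forever. We therefore bound the truncated expansion uniformly over all small inputs. At each step, the truncation error is treated as a new input. In this way the truncated expansion represents the actual iterate exactly.

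## 5. Proof of Theorem 2.2

### 5.1. Setting

Since $\nu\ge1/n$ and $\rho\le1$, a large $C$ allows us to assume that $n$ is large.

Replace each rectangular matrix $M$ by its symmetrization $\begin{pmatrix}0&M\\M^T&0\end{pmatrix}$, keeping the same name. This preserves $\|\cdot\|$ and $\|\cdot\|_\infty$, and commutes with the odd function $f$. Let $I_1,I_2$ be the two blocks of indices. Let $P$ project onto the range of $A$, and put $Q=I-P$.

Set
$$m=\lfloor1/\nu\rfloor\le n,\qquad d=m\rho,\qquad N=20K,\qquad\gamma=C_0\sqrt{N/d},\qquad\beta=\sigma\sqrt{nm},$$
where the absolute constant $C_0$ is fixed in Lemma 6.2. Then $\|P\mathbf e_i\|^2\le1/m$, and we may assume that $d/N$ is as large as we wish.

Let $\Xi$ and $Z$ be the symmetrizations of $(\omega_{ij}/\rho-1)$ and $(z_{ij}/\beta)$. If $\sigma=0$, put $Z=0$. Define $\mathcal H(M)=\Xi\circ M$. For any run,
$$\frac{\tilde A_t}{\tau_t}=\frac A{\tau_t}+E_t,\qquad E_t=2\mathcal H\Big(\frac{A-X_t}{\tau_{t-1}}\Big)+\frac\beta{\tau_t}Z, \tag{4}$$
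where $\tau_{-1}=2\tau_0$.

**Definition 5.1.** A deterministic complex $n\times n$ matrix is *flat* if it equals $S^*S'$, where $S$ and $S'$ have norm at most one and all their columns have length at most $m^{-1/2}$.

Flat matrices have norm at most one and entries at most $1/m$. They are closed under conjugation and transposition. Two examples matter:

- $PMP$ is flat whenever $\|M\|\le1$.
- $v_iv_j^*$ is flat, where $v_1,\dots,v_n$ is the orthonormal Fourier basis of $\mathbb C^n$.

**Definition 5.2.** We define letters and words recursively.

- A *letter* is either $Z$, or $\mathcal H(D)$ for a word $D$.
- A *word* is a finite product of flat matrices and letters, with at least one flat factor.

A letter in such a product is *inner* if there is a flat factor somewhere to its left and another somewhere to its right. Otherwise it is *outer*.

The *degree* and *weight* of a letter are
$$\deg Z=1,\quad w(Z)=\frac\gamma\Lambda,\qquad\deg\mathcal H(D)=1+\deg D,\quad w(\mathcal H(D))=\frac\gamma\Lambda w(D).$$
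If a word $D$ has letters $G_1,\dots,G_\ell$, of which $o$ are outer, then
$$\deg D=\sum_i\deg G_i,\qquad w(D)=\Lambda^o\prod_iw(G_i).$$

### 5.2. The main lemmas

**Lemma 5.3.** *Let $q\ge2$ be even. For every letter $G$ and every word $D$ of degree at most $N/q$,*
$$\mathbb E\|G\|^q\le n^2w(G)^q,\qquad\mathbb E\|D\|_\infty^q\le n^2\big(w(D)/m\big)^q.$$

Put $g(x)=x-f(x)$ and
$$\Phi(A',E)=A'-f(A'+E)=g(A'+E)-E.$$
Below, a linear combination may be an integral against a finite complex measure. Sums of absolute coefficients are then integrals against its total variation.

**Lemma 5.4.** *We have $\sup_{\mathbb R}|g|\le\Lambda-1$. There is also an absolute constant $C_1\ge1$ with the following property. For every real symmetric $A'=PA'P$, there are $\ell$-linear maps $\Phi_\ell$, $0\le\ell<K$, such that:*

*(a) $\Phi_\ell$ is a linear combination of products of its $\ell$ arguments and at least one flat matrix. If $o$ denotes the number of outer arguments in a product, then*
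$$\sum|\text{coefficient}|\,\Lambda^o\le C_1^{\ell+1}\Lambda.$$

*(b) For real symmetric $E$ with $\|E\|\le1/8$,*
$$\Big\|\Phi(A',E)-\sum_{\ell<K}\Phi_\ell(E,\dots,E)\Big\|\le C_1\Lambda(4\|E\|)^K.$$

The *rounding* of a symmetric matrix keeps its eigenvectors. It replaces eigenvalues of absolute value below $n^{-10}$ by zero, and clips the others to $[-n^{10},n^{10}]$.

**Lemma 5.5.** *If $\bar A$ is the rounding of $A'$, and $E$ is real symmetric with $\|E\|\le1/4$, then $\|\Phi(A',E)-\Phi(\bar A,E)\|\le n^{-5}$.*

### 5.3. Proof of the theorem using the lemmas

Fix the constants
$$\epsilon=\frac{e^{-6}}{8C_1},\qquad\lambda=\frac e\epsilon,\qquad\eta=\frac1{20C_1^2\lambda}.$$
Note that $\beta\gamma=C_0\sigma\sqrt{nN/\rho}$. Hence, for large $C$, we have $\gamma\le\eta$, and (3) implies $\beta/\tau_t\le\eta\Lambda/\gamma$.

**Step 1: the expansion with inputs.** Fix $\tau_0\ge\|A\|$ in $2^{\mathbb Z}$. Let $\bar A_t$ be the rounding of $A/\tau_t$, and let $\Phi_{t,\ell}$ be the maps of Lemma 5.4 for $\bar A_t$.

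An *input* is a sequence of matrices $W_t$, $t\ge-1$, and numbers $a_t$, $t\ge0$, with
$$\|W_t\|\le n^{-2},\qquad|a_t|\le\eta\Lambda/\gamma.$$
Set $\Delta_{-1,0}=\bar A_{-1}+W_{-1}$ and $\Delta_{-1,k}=0$ for $k\ge1$. For $t\ge0$, define
$$\begin{aligned}
E_{t,k}&=2\mathcal H(\Delta_{t-1,k-1})+\mathbf 1_{k=1}\,a_tZ,&&1\le k\le K,\\
\Delta_{t,0}&=\Phi_{t,0}+W_t,\\
\Delta_{t,k}&=\sum_{\ell\ge1}\ \sum_{k_1+\dots+k_\ell=k}\Phi_{t,\ell}(E_{t,k_1},\dots,E_{t,k_\ell}),&&1\le k<K,
\end{aligned}\tag{5}$$
where all $k_i\ge1$.

Expand each $W_t$ in the $n^2$ flat matrices $v_iv_j^*$. Every coefficient has absolute value at most $n^{-2}$. Then (5) expresses $E_{t,k}$ as a combination of letters of degree $k$, and $\Delta_{t,k}$ as a combination of words of degree $k$. The letters and words do not depend on the input.

Bound each coefficient by taking absolute values and replacing every input variable by its largest allowed size. Let $\alpha_{t,k}$ and $\delta_{t,k}$ be the sums of these bounds times the weights, for $E_{t,k}$ and $\Delta_{t,k}$ respectively. Lemma 5.4(a) gives
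$$\alpha_{t,k}\le\frac{2\eta}\Lambda\delta_{t-1,k-1}+\eta\mathbf 1_{k=1},\qquad\delta_{t,0}\le2C_1\Lambda,$$
and, for $k\ge1$,
$$\delta_{t,k}\le\Lambda\sum_{\ell\ge1}C_1^{\ell+1}\sum_{k_1+\dots+k_\ell=k}\prod_i\alpha_{t,k_i}.$$

We claim that $\sum_k\delta_{t,k}\lambda^k\le3C_1\Lambda$ for all $t$. This holds for $t=-1$, because $\bar A_{-1}$ is flat. If it holds for $t-1$, then
$$\sum_k\alpha_{t,k}\lambda^k\le\eta\lambda(6C_1+1)\le\frac1{2C_1}.$$
It follows that $\sum_k\delta_{t,k}\lambda^k\le2C_1\Lambda+C_1\Lambda\sum_{\ell\ge1}2^{-\ell}$, which proves the claim. In particular,
$$\alpha_{t,k}\le\lambda^{-k},\qquad\delta_{t,k}\le3C_1\Lambda\lambda^{-k}. \tag{6}$$

**Step 2: one event for all inputs and all times.** Let $E^\#_{t,k}$ be the sum of the coefficient bounds times the spectral norms of the letters. This random variable dominates $\|E_{t,k}\|$ for every input. Define $\Delta^\#_{t,k}$ in the same way, using $\|\cdot\|_\infty$.

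For $k\ge1$, let $q$ be the largest even integer with $qk\le N$. Then $qk\ge18K$. Lemma 5.3, Minkowski's inequality and (6) give $\|E^\#_{t,k}\|_{L^q}\le n^{2/q}\lambda^{-k}$, and similarly for $\Delta^\#_{t,k}$. By Markov's inequality, each of the bounds
$$E^\#_{t,k}\le\epsilon^k,\qquad\Delta^\#_{t,k}\le3C_1\Lambda\epsilon^k/m \tag{7}$$
fails with probability at most $n^2e^{-qk}\le n^{-16}$. For $k=0$, the second bound holds deterministically.

These random variables depend on $(\tau_0,t)$ only through $\min\{t,K\}$ and the matrices $\bar A_s$ with $\max\{-1,t-K\}\le s\le t$. As $j$ ranges over $\mathbb Z$, the rounding of $2^jA$ changes only $O(n\log n)$ times. Thus there are only $O(n\log^4n)\le n^2$ distinct variables. With probability at least $1-n^{-14}$, (7) holds for all $\tau_0,t,k$. We work on this event.

**Step 3: every run comes from an input.** Fix a run, and take $a_t=\beta/\tau_t$ as long as (3) holds. We choose the matrices $W_t$ inductively so that
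$$\frac{A-X_{t+1}}{\tau_t}=\sum_{k<K}\Delta_{t,k}. \tag{8}$$
For $t=-1$, take $W_{-1}=A/\tau_{-1}-\bar A_{-1}$, whose norm is at most $n^{-10}$.

Suppose that (8) holds at time $t-1$. By (4), (5) and (7),
$$E_t=\sum_{k\le K}E_{t,k},\qquad\|E_t\|\le2\epsilon\le1/8.$$
The terms $\Delta_{t,k}$ with $k\ge1$ do not involve $W_t$. So there is a unique $W_t$ for which (8) holds. It is a sum of four errors:

- The error in (2) has norm at most $n^{-3}$.
- Replacing $A/\tau_t$ by $\bar A_t$ costs at most $n^{-5}$, by Lemma 5.5.
- The Taylor remainder has norm at most $C_1\Lambda(8\epsilon)^K\le C_1\Lambda n^{-6}$.
- The terms $\Phi_{t,\ell}(E_{t,k_1},\dots,E_{t,k_\ell})$ with $j=\sum k_i\ge K$ are omitted from (5). Since $j$ has at most $2^j$ compositions, their total norm is at most $\sum_{j\ge K}2^jC_1^{j+1}\Lambda\epsilon^j\le2C_1\Lambda n^{-6}$.

Thus $\|W_t\|\le n^{-2}$, and the induction continues.

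The first assertion of the theorem follows from $\|E_t\|\le1/8$. For the second,
$$\|A-X_{t+1}\|/\tau_t\le\sup|g|+\|E_t\|+n^{-3}\le\Lambda.$$
For the third, (7) and (8) give $\|A-X_{t+1}\|_\infty\le6C_1\Lambda\tau_t/m\le12C_1\nu\Lambda\tau_t$. ∎

## 6. Proofs of the main lemmas

Consider a multigraph, with loops allowed, whose edges are oriented and carry $n\times n$ matrices. Its *value* is
$$\sum_s\ \prod_{a\to a'}M^{a\to a'}_{s(a)s(a')},$$
where $s$ ranges over all labelings of the vertices by $\{1,\dots,n\}$.

### 6.1. A combinatorial lemma

The next proof uses auxiliary tensor factors, in the spirit of [2, 18].

**Lemma 6.1.** *Suppose that a multigraph has $v$ vertices, $L$ edges, $c$ components, and only even degrees. If every edge carries a flat matrix, then its value is at most $(n/m)^cm^{v-L}$ in absolute value. This remains true if the label of each vertex is restricted to a prescribed set.*

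*Proof.* Both sides multiply over components, and a vertex without edges contributes at most $n$. So assume that the graph is connected and $L\ge1$.

Take an Euler circuit $a_0,a_1,\dots,a_L=a_0$. After transposing where necessary, its $l$-th edge carries $S_l^*S'_l$ in the direction of travel. Fix the label $i$ of $a_0$, and put $R_{l,y}=(S'_l\mathbf e_y)(S_{l+1}\mathbf e_y)^*$. The product of the edge entries is
$$(S_1\mathbf e_i)^*R_{1,s(a_1)}\cdots R_{L-1,s(a_{L-1})}(S'_L\mathbf e_i).$$
For sums over any set of labels, flatness gives
$$\Big\|\sum_yR_{l,y}\Big\|\le1,\qquad\max\Big\{\|R_{l,y}\|,\ \Big\|\sum_yR_{l,y}^*R_{l,y}\Big\|,\ \Big\|\sum_yR_{l,y}R_{l,y}^*\Big\|\Big\}\le\frac1m.$$

We write the sum over the other labels as a composition of operators, read from right to left. A vertex $a\ne a_0$ visited once gives the operator $\sum_yR_{l,y}$. A vertex $a\ne a_0$ visited $\ell\ge2$ times gets its own auxiliary tensor factor, and we use:

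- $u\mapsto\sum_yR_{l,y}u\otimes\mathbf e_y$ at its first occurrence, with norm at most $m^{-1/2}$;
- $u\otimes\mathbf e_y\mapsto R_{l,y}u\otimes\mathbf e_y$ at each intermediate occurrence, with norm at most $m^{-1}$;
- $u\otimes\mathbf e_y\mapsto R_{l,y}u$ at its last occurrence, with norm at most $m^{-1/2}$.

Each operator acts as the identity on the other auxiliary factors. Their composition is exactly the required sum.

Thus a vertex $a\ne a_0$ visited $\ell$ times contributes at most $m^{1-\ell}$. Each visit to $a_0$ contributes at most $1/m$, where the two end vectors count as one visit. There are $L$ visits in all, so the sum is at most $m^{v-1-L}$. Summing over $i$ completes the proof. ∎

### 6.2. The all-ones model

Let $\omega'$ be an $m\times m$ matrix of independent Poisson($\rho$) variables. Put $\xi'_{ij}=\omega'_{ij}/\rho-1$ and $B=(\xi'_{ij})/m$.

Let $F$ be a forest with $h$ vertices and $k$ edges, whose non-isolated vertices are properly colored by $1$ and $2$. Orient its edges from color $1$ to color $2$, and define
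$$\hom(F)=m^{-h}\sum_{s:V(F)\to\{1,\dots,m\}}\ \prod_{a\to a'}\xi'_{s(a)s(a')}.$$

Given a partition $\pi$ of the edges, merge the endpoints of equal color within each block. Let $v(\pi)$ be the number of vertices that remain. The cumulant of order $\ell\ge2$ of $\xi'_{ij}$ is $\rho^{1-\ell}$. The moment-cumulant formula therefore gives
$$\mathbb E\hom(F)=\sum_\pi\rho^{|\pi|-k}m^{v(\pi)-h}, \tag{9}$$
where the sum is over partitions without singletons.

Call a set of marked edges *admissible* if, in each component, the marked edges form a single path, possibly empty.

**Lemma 6.2.** *For a sufficiently large absolute constant $C_0$, the following holds. If $k\le N$ and $F$ has an admissible set of $j$ marked edges, then*
$$\mathbb E\hom(F)\le(\gamma/2)^k\Lambda^{-j}.$$

*Proof.* We first bound (9) for any forest with $k\le d$ edges. After merging, there are at most $|\pi|$ distinct edges and at most $h-k$ components. Hence $v(\pi)\le|\pi|+h-k$, and the term of $\pi$ is at most $d^{|\pi|-k}$. There are at most $\binom kak^{k-a}$ partitions with $a$ blocks, and only $a\le k/2$ occurs. Therefore
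$$\mathbb E\hom(F)\le\big(2\sqrt{k/d}\big)^k. \tag{10}$$

For a rooted colored tree $T$ with $1\le k_T\le N$ edges, let $x_T(i)$ be the sum of the products of entries of $B$ over labelings with root label $i$. Let $q$ be the least even integer that is at least $N/k_T$. Gluing $q$ copies of $T$ at the root gives a tree $T'$ with at most $3N$ edges, and $\sum_ix_T(i)^q=m\hom(T')$. Since $m^{1/N}\le e$, (10) gives
$$\big\|\max_i|x_T(i)|\big\|_{L^{N/k_T}}\le\big(2e\sqrt{3N/d}\big)^{k_T}. \tag{11}$$

Next we show that
$$\big\|\,\|B\|\,\big\|_{L^N}\le\frac{C\sqrt{N/d}}{\log N}. \tag{12}$$
We use the following result [1, Corollary 3.12 and Remark 3.13], applied to a symmetrization. If an $m\times m$ matrix $Y$ has independent centered entries, bounded by $u$ and of variance at most $s^2$, then
$$\mathbb P\big(\|Y\|\ge Cs\sqrt m+y\big)\le2m\exp\big(-y^2/(Cu^2)\big).$$

Take $u=d^{1/4}$. By this result, the centered version of $(\omega'_{ij}\mathbf 1_{\omega'_{ij}\le u})$ has spectral norm at most $C(\sqrt d+u\sqrt N)$ in $L^N$.

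The centered version of the remaining part has norm at most $S+\mathbb ES$, where $S=\sum\omega'_{ij}\mathbf 1_{\omega'_{ij}>u}$. Choose $\theta$ with $e^\theta=u/(2e)$. Since $l!\ge(l/e)^l$ and $\rho\le1$,
$$\log\mathbb Ee^{\theta S}\le m^2\sum_{l>u}\frac{(\rho e^\theta)^l}{l!}\le m^2\sum_{l>u}(\rho/2)^l\le d^22^{1-u}\le\log2.$$
Thus $\|S\|_{L^N}\le2N/\theta\le CN/\log d$. As $B=(\omega'_{ij}-\rho)/d$ and $d\ge N$, these bounds prove (12).

Finally, $\hom$ is multiplicative over components. Take a component whose marked path has $j'$ edges. If $j'=0$, let the path be any single vertex. The component contributes
$$m^{-1}\mathbf 1^TD_0B_1D_1\cdots B_{j'}D_{j'}\mathbf 1.$$
Here each $B_a$ is $B$ or $B^T$, and $D_a=\operatorname{diag}(x_T)$ for the tree $T$ hanging at the $a$-th vertex of the path. A trivial tree gives the identity. Consequently,
$$|\hom(F)|\le\|B\|^j\prod_T\max_i|x_T(i)|,\qquad j+\sum_Tk_T=k.$$
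Apply Hölder's inequality with (11) and (12), and use $\Lambda\le4\log N$. ∎

### 6.3. The comparison

A *diagram* is a multigraph whose edges carry flat matrices, $Z$ or $\Xi$, subject to two conditions:

- The flat edges and the $Z$-edges form a connected spanning graph with even degrees. We call it the *skeleton*.
- The $Z$-edges and the $\Xi$-edges form a forest. We call them the *random edges*.

**Lemma 6.3.** *Suppose that a diagram has $h$ vertices, $L$ skeleton edges and $k\le N$ random edges, with an admissible set of $j$ marked random edges. Then its expected value is at most $(n/m)\,m^{h-L}\gamma^k\Lambda^{-j}$ in absolute value.*

*Proof.* Let $F$ be the spanning forest of random edges. Color each non-isolated vertex of $F$ by the block $I_1$ or $I_2$ containing its label. Only proper colorings contribute, and there are at most $2^k$ of them. Fix one.

Expand the expectation in joint cumulants. A cumulant vanishes unless all of its edges refer to the same matrix entry. For one entry, consider $\ell\ge2$ edges, of which $\ell'$ carry $Z$. The compound Poisson formula shows that their joint cumulant is
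$$\rho^{1-\ell}\,\mathbb E(\zeta/\beta)^{\ell'}.$$
It vanishes for odd $\ell'$, and is at most $\rho^{1-\ell}(nm)^{-\ell'/2}$ otherwise. First cumulants vanish.

So we need only consider partitions $\pi$ without singletons in which every block has an even number of $Z$-edges. Let $k_Z$ be the total number of $Z$-edges. Merge vertices as in (9). The skeleton remains connected, with even degrees.

The $Z$-edges of each block are now parallel. Deleting all $Z$-edges therefore leaves even degrees and at most $1+k_Z/2$ components. By Lemma 6.1, the contribution of $\pi$ is at most
$$\rho^{|\pi|-k}(nm)^{-k_Z/2}\Big(\frac nm\Big)^{1+k_Z/2}m^{v(\pi)-L+k_Z}=\frac nm\,\rho^{|\pi|-k}m^{v(\pi)-L}.$$
By (9), the sum over $\pi$ is at most $(n/m)m^{h-L}\,\mathbb E\hom(F)$. Apply Lemma 6.2 and sum over the colorings. ∎

### 6.4. Proof of Lemma 5.3

We represent each word or letter by a graph with two terminals. Its $(x,y)$ entry is the sum over labelings in which the terminals have labels $x$ and $y$. A flat matrix or $Z$ is a single edge. Multiplication is concatenation. The operation $\mathcal H$ adds a $\Xi$-edge between the terminals.

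Thus the flat edges and $Z$-edges form a path through all vertices. Each occurrence of a letter, at any depth, corresponds to one random edge. Mark this edge if the letter is inner in its word. If a word $D$ has $k$ random edges and $j$ marked edges, then $w(D)=\gamma^k\Lambda^{-j}$.

*Claim.* The random edges of a word form a forest with an admissible marking. The terminals lie in different components, and these two components have no marked edges.

We argue by induction. Let $a_0,\dots,a_u$ be the successive endpoints of the $u$ factors of the word. Its random graph is built as follows:

1. Start from the path $a_0\cdots a_u$, and delete the edges corresponding to flat factors.
2. For each factor $\mathcal H(D')$, attach the two terminal components of $D'$ at the two endpoints. These are disjoint unmarked trees.
3. Add the other components of each $D'$ as separate components.

At least one edge is deleted in the first step. The pieces of the path containing $a_0$ and $a_u$ consist of the outer letters. The other pieces consist of the inner letters. This proves the claim.

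For a word $D$, glue $q/2$ copies of $D$ and $q/2$ copies of its complex conjugate at both terminals. The value of this graph is $\sum_{x,y}|D_{xy}|^q$. Its skeleton consists of $q$ parallel paths, so its degrees are even and $h-L=2-q$. By the claim, it is a diagram with an admissible marking. Lemma 6.3 bounds its expectation by $nm^{1-q}w(D)^q$. This gives the second inequality.

For a letter $G$, the adjoint $G^*$ is a letter of the same degree and weight. Moreover,
$$\|G\|^q\le\sum_{i=1}^n\operatorname{tr}\big[v_iv_i^*(GG^*)^{q/2}\big].$$
Each trace is the value of a graph whose skeleton is a cycle, so $h=L$. The flat edge $v_iv_i^*$ prevents the $q$ top-level random edges from closing up. They form a path with unmarked trees attached, and we mark them too. Lemma 6.3 bounds the expectation of each trace by $(n/m)w(G)^q$. This gives the first inequality. ∎

### 6.5. Proof of Lemma 5.4

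**Scalar estimates.** Let $\psi=\tanh^{2b}$. Consider $z=x+iy$ with $|y|\le1/2$, and put $u=be^{-2|x|}$. Since $\cos2y\ge1/2$,
$$|\tanh z|^2=\frac{\cosh2x-\cos2y}{\cosh2x+\cos2y}\le\exp(-e^{-2|x|}),\qquad|\cosh z|^{-2}\le4e^{-2|x|}.$$
The Schwarz lemma also gives $|\tanh z|\le2|z|$. It follows that
$$|1-\psi(z)|\le\min\{2,4u\},\qquad|\psi'(z)|\le8ue^{-u/2}|\tanh z|^{b-1}. \tag{13}$$
Note that $ue^{-u/2}\le Ce^{-|2|x|-\Lambda|}$. On the real line $0\le\psi\le1$, so $|g|\le\frac12\log(4b)\le\Lambda-1$. Also $|f'|\le C\Lambda$ there.

For $0\le k\le K$, we have
$$|z|^{-k}|\tanh z|^{b-1}\le5^k(\Lambda+|x|)^{-k}. \tag{14}$$
This is immediate if $|x|\ge\Lambda/4$. Otherwise the left side is at most
$$2^k|\tanh z|^{b/2}\le2^ke^{-K^2/4}\le2^k(2\Lambda)^{-K}.$$

Set $g_0=g$, and $g_k(z)=f(z)/z^k$ for $1\le k\le K$. Then
$$g_0'=1-\psi-z\psi',\qquad g_k'=(1-k)z^{-k}\psi+z^{1-k}\psi'\quad(k\ge1).$$
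By (13) and (14), both $\sup_{\mathbb R}|g_k|$ and the $L^2$ norm of $g_k'$ on each horizontal line in the strip are at most $C^{k+1}\Lambda^{1-k}$.

By the Paley–Wiener theorem, $g_k'(x)=\int\phi_k(s)e^{isx}ds$, and $\|\phi_k(s)e^{|s|/2}\|_{L^2}$ obeys a bound of the same form. The Cauchy–Schwarz inequality then gives
$$\int|\phi_k(s)|e^{|s|/4}ds\le C^{k+1}\Lambda^{1-k}. \tag{15}$$

**Taylor terms.** We have
$$g_k(A'+E)-g_k(A')=\int\phi_k(s)\,\frac{e^{is(A'+E)}-e^{isA'}}{is}\,ds.$$
Expand the exponential in its Dyson series. The part of degree $j\ge1$ in $E$ is a combination of products
$$e^{is_0A'}Ee^{is_1A'}\cdots Ee^{is_jA'}. \tag{16}$$
By (15), the sum of its absolute coefficients is at most
$$\int|\phi_k(s)|\frac{|s|^{j-1}}{j!}\,ds\le4^jC^{k+1}\Lambda^{1-k}.$$
Taking $k=0$ proves (b), provided that $\Phi_\ell(E,\dots,E)$ is the Taylor term of degree $\ell$. It remains to write these terms in the form (a).

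**Inserting a flat factor.** Let $Y=A'+E$ and $f_k(x)=f(x)/x^k$. Since $QY=QE$ and $YQ=EQ$,
$$f_k(Y)=Pf_k(Y)+QEf_{k+1}(Y)=f_k(Y)P+f_{k+1}(Y)EQ.$$
Iterate these identities, first on the left and then on the right. Using $Pf(Y)P=A'+PEP-Pg(Y)P$, we obtain, as $E\to0$,
$$\Phi(A',E)=Pg_0(Y)P-PEP-\sum_{1\le a+a'<K}(QE)^aPg_{a+a'}(Y)P(EQ)^{a'}+O(\|E\|^K).$$

Insert the Taylor expansion of each $g_k(Y)$. Its constant term gives $Pg_k(A')P$, which is $C^{k+1}\Lambda^{1-k}$ times a flat matrix. In (16), the first and last exponentials combine with $P$ into flat matrices. Every other exponential is $I$ plus twice a flat matrix. Finally, expand $Q=I-P$.

Consider the terms with given $a,a',j$, and put $k=a+a'$. They have degree $\ell=k+j$, at least one flat factor, and at most $k$ outer arguments. Their absolute coefficients sum to at most $2^k12^jC^{k+1}\Lambda^{1-k}$. There are at most $(\ell+1)^2$ choices of $(a,a')$. Multiplying by $\Lambda^k$ and summing, and including the term $PEP$, proves (a). ∎

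### 6.6. Proof of Lemma 5.5

Use Cauchy's formula for $g$ on the two lines $\operatorname{Im}z=\pm1/2$. Put $R=(z-A')^{-1}$ and $\bar R=(z-\bar A)^{-1}$. Both have norm at most $2$, and
$$(z-A'-E)^{-1}-(z-\bar A-E)^{-1}=(I-RE)^{-1}(R-\bar R)(I-E\bar R)^{-1}.$$
The right side has norm at most $4\|R-\bar R\|$. This is at most $16n^{-10}$ for $|z|\le n$, and at most $16$ everywhere. By (13), $\int|g|\,|dz|\le C\Lambda^2$, and the part with $|z|>n$ is at most $e^{-n}$. The lemma follows. ∎

## 7. Proof of Theorem 2.1

We work on the event of Theorem 2.2, with $\sigma=0$.

### 7.1. Convergence

Apply that theorem with the least power of two that is at least $\|A\|$. It gives $\|\rho^{-1}\omega\circ A-A\|\le\|A\|/2$. Hence the value $\tau_0$ in Algorithm 1 lies between $\|A\|$ and $6\sqrt n\|A\|$.

Since $|f|\le n^{-5}$ on $[-1,1]$, the algorithm produces a run. By Weyl's inequality, the $(r+1)$-st singular value of $\tilde A_t$ is at most $\tau_t/4$. Thus $\operatorname{rank}X_{t+1}\le r$. Also,
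$$\|X_{t+1}-A\|\le6\Lambda\sqrt n\,2^{-t}\|A\|\le n\,2^{-t-1}\|A\|.$$

### 7.2. Running time

It suffices to compute a matrix of rank at most $r$ satisfying (2). Put $Y=\tilde A_t/\tau_t$, in rectangular form. Draw a fresh standard Gaussian $n_2\times r$ matrix $G$, and let $\Pi$ project onto the column space of $(YY^T)^jYG$. We output $X_{t+1}=\tau_tf(\Pi Y)$ in factored form.

Since $Y$ is a sparse matrix plus a matrix of rank at most $r$, this takes $O(j(|\Omega|r+nr^2))$ operations. We show that $j=O(\log(n+t))$ is enough.

Let $V_r$ contain the top $r$ right singular vectors of $Y$. For an $r\times r$ Gaussian matrix, the inverse has norm above $x$ with probability at most $C\sqrt r/x$ [10]. Hence, outside an event of probability $(n+t)^{-14}$,
$$\|G\|\,\|(V_r^TG)^{-1}\|\le(n+t)^C.$$

Let $(s_i,u_i,v_i)$ be a singular triple of $Y$ with $s_i>1$, so that $i\le r$. The vector $G(V_r^TG)^{-1}\mathbf e_i$ differs from $v_i$ by a vector orthogonal to the columns of $V_r$. The range of $\Pi$ therefore contains $s_i^{2j+1}u_i$ up to an error of at most $4^{-2j}(n+t)^C$. For a suitable $j=O(\log(n+t))$, this gives $s_i\|(I-\Pi)u_i\|\le n^{-10}$.

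Write $Y=Y_1+Y_2$, where $Y_1$ contains the singular values above one. Let $P_1$ project onto the column space of $Y_1$. Then $(I-\Pi)Y_1$ and $(I-\Pi)P_1$ have norm at most $n^{-9}$. Consequently,
$$\|\Pi Y-(Y_1+Y_2')\|\le2n^{-9},\qquad Y_2'=(I-P_1)\Pi Y_2.$$

Both $Y_2$ and $Y_2'$ have norm at most one, and their row and column spaces are orthogonal to those of $Y_1$. Thus $\|f(Y)-f(Y_1+Y_2')\|\le2n^{-5}$. Since $|f'|\le C\Lambda$, the matrix function $f$ is $C\Lambda$-Lipschitz in the Frobenius norm. Altogether,
$$\|f(\Pi Y)-f(Y)\|\le2n^{-5}+C\Lambda\sqrt n\,n^{-9}\le n^{-3}.$$
This is (2). The failure probabilities sum over $t$ to at most $n^{-12}$, which completes the proof. ∎

## References

1. A. S. Bandeira and R. van Handel, *Sharp nonasymptotic bounds on the norm of random matrices with independent entries*, Ann. Probab. 44 (2016).
2. A. Buchholz, *Operator Khintchine inequality in non-commutative probability*, Math. Ann. 319 (2001).
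3. J.-F. Cai, X. Lu and J. You, *Near-optimal nonconvex matrix completion*, preprint (2026). Cited from memory; details not verified.
4. E. Candès and B. Recht, *Exact matrix completion via convex optimization*, Found. Comput. Math. 9 (2009).
5. E. Candès and T. Tao, *The power of convex relaxation: near-optimal matrix completion*, IEEE Trans. Inform. Theory 56 (2010).
6. J. Chen, D. Liu and X. Li, *Nonconvex rectangular matrix completion via gradient descent without $\ell_{2,\infty}$ regularization*, IEEE Trans. Inform. Theory 66 (2020).
7. Y. Chen, *Incoherence-optimal matrix completion*, IEEE Trans. Inform. Theory 61 (2015).
8. Y. Chen, Y. Chi, J. Fan, C. Ma and Y. Yan, *Noisy matrix completion: understanding statistical guarantees for convex relaxation via nonconvex optimization*, SIAM J. Optim. 30 (2020).
9. L. Ding and Y. Chen, *Leave-one-out approach for matrix completion: primal and dual analysis*, IEEE Trans. Inform. Theory 66 (2020).
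10. A. Edelman, *Eigenvalues and condition numbers of random matrices*, SIAM J. Matrix Anal. Appl. 9 (1988).
11. E. Hariri, *Optimal matrix completion*, arXiv:2611.40571.
12. P. Jain, R. Meka and I. Dhillon, *Guaranteed rank minimization via singular value projection*, NIPS 2010.
13. P. Jain and P. Netrapalli, *Fast exact matrix completion with finite samples*, COLT 2015.
14. J. Kelner, J. Li, A. Liu, A. Sidford and K. Tian, *Matrix completion in almost-verification time*, FOCS 2023.
15. R. Keshavan, A. Montanari and S. Oh, *Matrix completion from a few entries*, IEEE Trans. Inform. Theory 56 (2010).
16. V. Koltchinskii, K. Lounici and A. Tsybakov, *Nuclear-norm penalization and optimal rates for noisy low-rank matrix completion*, Ann. Statist. 39 (2011).
17. R. Mazumder, T. Hastie and R. Tibshirani, *Spectral regularization algorithms for learning large incomplete matrices*, J. Mach. Learn. Res. 11 (2010).
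18. J. Mingo and R. Speicher, *Sharp bounds for sums associated to graphs of matrices*, J. Funct. Anal. 262 (2012).
19. L. Tran and V. Vu, *Fast exact recovery of noisy matrix from few entries: the infinity norm approach*, preprint (2025).
20. P. Tran and V. Vu, *New matrix perturbation bounds with relative strength: perturbation of eigenspaces*, arXiv preprint (2024).
21. H. Yan, Y. Cao, Y. Tong, Q. Zhang, C. Lu, X. Hu and B. Zhou, *Achieving order-optimal matrix completion via nuclear norm minimization*, arXiv:2612.05894.

## Appendix A. Sharpness of Theorem 2.1

We recall the coupon collector obstruction of [5]. Let $n_1=n_2$, suppose that $r$ divides $n_1$, and take an integer $1\le m\le n_1/r$.

Split the rows into $r$ equal groups, and choose $r$ disjoint groups of $m$ columns. Let $A=\sum_{k\le r}x_ky_k^T$, where $x_k$ is a sign vector supported on the $k$-th row group and $y_k$ is the indicator of the $k$-th column group. Then $A$ has rank $r$ and $\nu=1/m$.

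Suppose that $p\le\min\{\frac12,\frac14\nu\log n\}$. Each row independently has no revealed nonzero entry with probability
$$(1-p)^m\ge e^{-2pm}\ge n^{-1/2}.$$
With probability $1-o(1)$, such a row exists. Changing its sign preserves the rank, the coherence and all observations. So no method can recover every matrix in this family with high probability, and the condition $p\ge C\nu\log n$ is optimal up to the constant $C$.
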